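# Supercooled states of the planar Potts model in the thermodynamic limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** The single-spin dynamics of the two-dimensional Potts ferromagnet is studied on the infinite lattice, for every $q\ge5$, after a shallow quench from the disordered phase to the inverse temperature $\beta_q+\delta$ just beyond the transition. We prove that the supercooled state has a lifetime between $e^{a/\delta}$ and $e^{C/\delta}$. Up to time $e^{a/\delta}$ the energy stays on a plateau above its equilibrium value, while the self-correlation function decays rapidly and does not age. Dynamical metastability in this model is therefore not a finite size effect.

## 1. Introduction

A system cooled across a first order transition can remain for a long time in the phase that has lost its stability. For the field-driven transition of the Ising model this is understood rigorously. Schonmann [1] found the order of the logarithm of the lifetime in infinite volume, and Schonmann and Shlosman [2] found its exact asymptotics in the plane. Their proofs use the fact that the Ising dynamics preserves an ordering of the configurations.

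The spin dynamics of the Potts model has no such monotonicity, and the existence of metastable states at its temperature-driven transition has been debated since Binder [3]. Meunier and Morel [4] argued from a droplet expansion that the metastable temperature interval closes as the system grows. Petri, Ibáñez de Berganza and Loreto [5] observed an energy plateau and a rapidly decaying self-correlation in simulations of finite lattices with $q=12$ and $q=50$. They asked whether the pseudo-spinodal temperature $T_s$, where the relaxation time meets the lifetime, stays below the transition temperature $T_q$ in an infinite system.

The purpose of this paper is to prove that it does, for every $q\ge5$, and to determine the order of the logarithm of the lifetime. Monotonicity is replaced by an entropy estimate, iterated over increasing length scales.

Section 2 defines the model, reviews earlier findings and states the theorem. Section 3 contains the proof. Section 4 lists what remains open.

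## 2. Potts model dynamics close to the transition temperature

The spins $\sigma_x\in\{1,\dots,q\}$, $x\in\mathbb Z^2$, have Hamiltonian
$$\mathcal H=\sum_{\langle xy\rangle}\mathbf 1\{\sigma_x\ne\sigma_y\}.$$
For $q\ge5$ the transition at $\beta_q=\log(1+\sqrt q)$ is discontinuous [6,7]. The equilibrium energy per site drops there from $e_{\rm dis}$ to $e_{\rm ord}<e_{\rm dis}$.

Each spin is updated at the rings of a rate-one Poisson clock. The rule is either heat-bath, or Metropolis with a uniform proposal among the $q$ colours. The dynamics runs at inverse temperature $\beta$ and starts from the disordered (free boundary) Gibbs state at $\beta_0$, where
$$\beta=\beta_q+\delta,\qquad \beta_q-\delta\le\beta_0\le\beta_q .$$
As in [5], the observables are the mean energy per site $e(t)$ and the self-correlation
$$c(t,t_w)=\frac{q\,\mathbb P\big(\sigma_0(t+t_w)=\sigma_0(t_w)\big)-1}{q-1}.$$

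Work subsequent to [5] falls into three groups.

- Simulations have supported both a spinodal distinct from $T_q$ [8] and a metastable interval that shrinks with the size [9]. The plateau has also been described by a formal large-$q$ expansion [10].
- Rigorous results on the spin dynamics cover the mean-field model [11] and rapid mixing above the transition temperature [12].
- At $\beta_q$, cluster dynamics is exponentially slow on the torus for $q>4$, and mixes in subexponential time with free boundaries for large $q$ [13].

None of these establishes a supercooled state on $\mathbb Z^2$.

**Theorem.** *Let $q\ge5$ and $N\ge1$. There are $a,C,\delta_0>0$, depending only on $q$ and $N$, such that for $0<\delta<\delta_0$ the following holds on the infinite lattice.*

*(i) There is $e_\delta$ with $|e_\delta-e_{\rm dis}|\le C\delta$ such that, for $t\le e^{a/\delta}$,*
$$|e(t)-e_\delta|\le C\min\{\delta^{1/2},(1+t)^{-N}\}.$$

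*(ii) There is a function $c_\delta$ such that, for $t,t_w\le e^{a/\delta}$,*
$$|c(t,t_w)|\le C(1+t)^{-N},\qquad |c(t,t_w)-c_\delta(t)|\le C(1+t_w)^{-N}.$$

*(iii) For all $t\ge2$,*
$$e(t)\le e_{\rm ord}+\frac{C}{\delta\log t}.$$

*Neither $e_\delta$ nor $c_\delta$ depends on $\beta_0$.*

Define the lifetime as the first time at which $e(t)\le(e_{\rm ord}+e_{\rm dis})/2$. By (i) and (iii), its logarithm is of order $1/\delta$. By (ii), the relaxation time on the plateau stays bounded as $\delta\to0$. Hence $T_s<T_q$ for the infinite system.

## 3. Metastable states

The candidate metastable state is the Gibbs measure with very large clusters forbidden, a restricted ensemble in the sense of [14]. Started from it, the system rarely nucleates. The difficulty is that the quench starts with an extensive excess of free energy, which might be spent on building a droplet. We show that this excess is dissipated first.

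### 3.1 Theoretical premises

Distances and diameters are taken in the maximum norm. We write $B(x,r)$ for a ball and $U^{+r}$ for the $r$-neighbourhood of $U$. The positive constants $c,C$ may change from line to line, and $\delta$ is always taken small enough.

We use the Edwards–Sokal representation [7]. On a finite graph $D\subset\mathbb Z^2$, a configuration $\xi=(\sigma,\omega)$ consists of spins and of a set $\omega$ of open bonds joining equal spins. Its weight is $v^{|\omega|}$, with $v=e^\beta-1$. Let $Z(D)$ be the partition function, $\mu_D$ the probability measure, and $\mu^0_D$ the same measure at $\beta_0$.

The cluster $\mathcal C_x$ of $x$ is always recorded with its colour and its open bonds. A function *depends on $U$* if it is determined by the spins in $U$ and the bonds touching $U$.

The bond marginal increases stochastically with $\beta$, with $D$ and with the wiring of the boundary. Conditioning on a decreasing event lowers it. Given some clusters, the rest is the model on the remaining graph. Besides these standard facts [7], two results are needed.

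**(A) Exponential decay [6].** There is $c_0\in(0,1]$ such that
$$\mu^0_D(\operatorname{diam}\mathcal C_x\ge r)\le e^{-2c_0r}$$
for all $D$ and all $\beta_0\le\beta_q$. We put $c_1=c_0/2$.

**(B) The pushing lemma [15, Lemma 13].** Consider $[0,\alpha w]\times[0,26w]$, wired on the left, top and right and free on the bottom. For each $w$, either the bond model or its dual has a lengthwise open crossing of $[0,\alpha w]\times[0,w]$ with probability at least $c^\alpha$, for all $\alpha\ge1$.

At $\beta_q$ the model is self-dual. Duality and monotonicity then give the form we use. Take any subgraph of $[0,n]\times[0,4w]$, with $3\le w\le n$, wired on the top row and free elsewhere. With probability at least $e^{-Cn/w}$, no open path joins the top row to row $2w$.

Fix a small $b>0$, and then a much smaller $a_0>0$. Set
$$\ell_*=\lfloor b/\delta\rfloor,\qquad t_*=3e^{a_0/\delta},\qquad \Lambda=B(0,e^{2a_0/\delta}).$$
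The constants in Lemmas 1–6 do not depend on $b$ or $a_0$.

By (A) and finite speed of propagation, replacing $\mathbb Z^2$ by $\Lambda$ with free boundary changes the law of the process near the origin, up to time $t_*$, by less than $e^{-1/\delta}$. We therefore work in $\Lambda$.

Let $G$ be the event that all clusters have diameter at most $\ell_*$, and let
$$\pi=\mu_\Lambda(\,\cdot\mid G).$$

**Lemma 1.** *(a) For every $D$ and every nonempty decreasing bond event $E\subset G$,*
$$\mu_D(\operatorname{diam}\mathcal C_x\ge r\mid E)\le Ce^{-c_0r}.$$

*(b) Let $y$ be a family of clusters of diameter at most $\ell_*$, covering $|y|$ sites. The probabilities that it occurs satisfy $\mu^0_\Lambda(y)\le e^{C\delta|y|}\pi(y)$.*

*(c) The marginals of $\mu^0_\Lambda$ and $\pi$ on $U$ are within $C\delta|U|$ in total variation.*

*Proof.* Suppose first that $D\subset B(x,\ell_*)$. A cluster $Y$ of diameter $r$ has $k\le8r^2$ open bonds, and its probability is $v^kZ(D\setminus Y)/Z(D)$. The ratio of partition functions is $q^{-|Y|}$ times the probability that all sites of $Y$ are isolated, so it decreases with $\beta$. For small $b$ this gives
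$$\mu_D(\mathcal C_x=Y)\le e^{C\delta r^2}\mu_D^0(\mathcal C_x=Y),\qquad C\delta r^2\le c_0r.\tag{1}$$
With (A), this proves the bound in (a) without conditioning, and hence also under any decreasing conditioning.

For general $D$, condition on the clusters not contained in $B(x,\ell_*)$. On $G$ they do not contain $x$, and we are back in the previous case.

Let $\iota(D,x)=qZ(D\setminus x)/Z(D)\ge c$ be the probability that $x$ is isolated. Let $\iota^0$ and $\iota^G$ be its analogues at $\beta_0$ and conditionally on $G$. The same conditioning, and then (1) summed over the clusters with $r\ge1$, give
$$\iota^G(D,x)\ge\iota(D\cap B(x,\ell_*),x)\ge\iota^0(D\cap B(x,\ell_*),x)-C\delta\ge\iota^0(D,x)-C\delta .$$
Removing the sites of $y$ one at a time expresses its probability as its weight times $|y|$ factors $\iota^0/q$, or $\iota^G/q$. This proves (b).

For (c), apply (b) to the family of clusters meeting $U$. By (A), its mean size under $\mu^0_\Lambda$ is at most $C|U|$, and it violates the diameter bound with probability at most $|U|e^{-c_0\ell_*}$. ∎

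The same product formula shows that every pattern on $U$ compatible with $G$ has $\pi$-probability at least $e^{-C|U|}$.

We extend the dynamics to the bonds. After a spin update at $x$, each bond at $x$ is redrawn, and is open with probability $1-e^{-\beta}$ if its ends agree. This process $\xi_t$ is reversible for $\mu_\Lambda$, and its spins follow the original dynamics. Let $P_t$ be its semigroup and $\nu_t=\mu^0_\Lambda P_t$.

The *reflected* process $\hat\xi_t$ uses the same randomness but rejects moves that leave $G$. It is reversible for $\pi$. Let $\mathcal E$ be its Dirichlet form, and put
$$I(m)=\mathcal E\big(\sqrt{m/\pi}\big),\qquad H(m|\lambda)=\sum_\xi m(\xi)\log\frac{m(\xi)}{\lambda(\xi)}.$$

### 3.2 Relaxation of small clusters

Put $\gamma(n)=n^{2/3}+\delta n^2$. The next proof adapts the strip argument of Martinelli [16], which was used for cluster dynamics in [13].

**Lemma 2.** *On any subgraph $D$ of an $n\times n$ box, the dynamics for $\mu_D$ satisfies the Poincaré and logarithmic Sobolev inequalities with constant $e^{C\gamma(n)}$.*

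*Proof.* The two constants differ by at most a factor $Cn^2$ [17]. Changing $\beta$ to $\beta_q$ costs a factor $e^{C\delta n^2}$. Given the spins, the bonds are independent, and averaging over them does not increase the Dirichlet form. So it suffices to prove the Poincaré inequality at $\beta_q$ for a mean-zero function $F$ of the spins, with $n$ large.

Number the rows $1,\dots,n$ and let $w=\lceil n^{2/3}\rceil$. For $0\le j<n/w$, let $\Pi_j$ be the conditional expectation given

- the clusters that meet rows $\le jw$, and
- the spins in rows $\ge(j+4)w$ and the bonds between them.

Apply these resamplings in order to two arbitrary configurations. Suppose that before step $j$ their clusters meeting rows $\le jw$ coincide and lie below row $(j+3)w$. This is vacuous for $j=0$.

Both copies then resample the same graph. In each, the bond law is the measure wired on row $(j+4)w$, conditioned on the decreasing event that different colours on that row are not connected.

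Explore the top cluster of the unconditioned wired measure bond by bond, keeping both copies below it by monotone coupling. When the exploration ends, closed bonds separate the unexplored part from the top in both copies. We sample that part identically in the two. By (B), the supposition then holds for $j+1$ with probability at least $e^{-Cn/w}$.

Thus $\Pi=\Pi_0\Pi_1\cdots$ couples any two configurations with probability at least $p=e^{-Cn^{2/3}}$. Both $\Pi$ and the self-adjoint kernel $\Pi^*\Pi$ contract oscillations by $1-p$. Hence $\|\Pi F\|_2^2\le(1-p)\|F\|_2^2$, and
$$\tfrac p2\|F\|_2\le\|F-\Pi F\|_2\le\sum_j\|F-\Pi_jF\|_2 .$$
Finally, $\Pi_j$ changes spins only in a strip of width $4w$. So $\|F-\Pi_jF\|_2^2$ is at most the mean variance of $F$ given the spins outside that strip. The canonical path bound [16] bounds this by $n^Ce^{Cw}$ times the Dirichlet form. ∎

Let $\ell$ be an integer with $C\le\ell\le\ell_*/100$. Call a cluster *small* if its diameter is at most $\ell$, and *large* otherwise.

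For $i=1,2,3$, let $\Gamma_i$ be the set of bonds crossing the horizontal and vertical lines with coordinates in $\frac12+30i\ell+90\ell\mathbb Z$. Every site is farther than $10\ell$ from at least one of these three grids.

Let $Q_i$ be the conditional expectation under $\pi$ given the large clusters and the clusters that use a bond of $\Gamma_i$. Put $Q=Q_1Q_2Q_3$.

If we condition only on the clusters that use $\Gamma_i$, the rest is a product of measures $\mu_D$, one for each tile. Further conditioning can only reduce the mean conditional variance and entropy. Lemma 2 and tensorization therefore give
$$\|F-Q_iF\|^2_{L^2(\pi)}\le\kappa_\ell\,\mathcal E(F),\qquad H(m|mQ_i)\le\kappa_\ell\, I(m),\qquad\kappa_\ell=e^{C\gamma(\ell)}.\tag{2}$$

To *erase* a cluster is to close its bonds and give its sites colour 1. Let $\xi^W$ be $\xi$ with everything erased except the large clusters meeting $W$. The next lemma says that $Q$ forgets the small clusters. It is a sweeping-out estimate of the type used in [18].

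**Lemma 3.** *If $h\ge0$ depends on $U$ and $W=U^{+300\ell}$, then $Qh(\xi)$ and $Qh(\xi^W)$ agree up to a factor $\exp(\pm e^{-c_1\ell}|W|)$.*

*Proof.* Let $Z^\ell$ and $\iota^\ell$ refer to the model with only small clusters. If $\operatorname{diam}D\le8\ell$, then
$$\iota^\ell(D,z)=\iota(D\cap B(z,\ell),z)\,\big(1+O(\ell^2e^{-c_0\ell})\big).\tag{3}$$
Indeed, by Lemma 1, allowing large clusters changes probabilities by $O(\ell^2e^{-c_0\ell})$. Also, conditioning on the clusters that leave $B(z,\ell)$ shows that $\iota(D,z)/\iota(D\cap B(z,\ell),z)$ lies in $[1-Ce^{-c_0\ell},1]$.

We may assume $h>0$. Let $s_x(h)$ be the largest change of $\log h$ caused by erasing a small cluster that contains $x$. If $x$ is farther than $\ell$ from $\Gamma_i$, then $s_x(Q_ih)=0$. We claim that for every $x$,
$$s_x(Q_ih)\le C\ell^2\max_{z\in B(x,4\ell)}s_z(h)+C\ell^4e^{-c_0\ell}.\tag{4}$$

Only a cluster $Y\ni x$ that uses $\Gamma_i$ matters. Erasing it adds its sites to the resampled graph, which changes from $D$ to $D'$.

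Let $\eta$ be the family of resampled clusters not contained in $B(x,4\ell)$. These avoid $B(x,3\ell)$, so the possible values of $\eta$ are the same for $D$ and $D'$. Its two laws are proportional to its weight times $Z^\ell(D\setminus\eta)$ and $Z^\ell(D'\setminus\eta)$ respectively.

Remove the sites of $Y$ one at a time and use (3). The ratio of these two partition functions is then independent of $\eta$ up to a factor $\exp(O(\ell^4e^{-c_0\ell}))$. The two laws of $\eta$ thus agree up to such a factor.

Given $\eta$, at most $C\ell^2$ erasures inside $B(x,4\ell)$ reduce any outcome, in either case, to one and the same configuration. This proves (4).

Since $x$ is farther than $10\ell$ from one of the grids, at most two applications of (4) give
$$s_x(Qh)\le C\ell^6e^{-c_0\ell}\le e^{-c_1\ell}.$$
To conclude, note that $Qh$ depends on $W$ and that at most $|W|$ small clusters meet $W$. ∎

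### 3.3 Large clusters

Let $\ell_0=\lceil K\log(1/\delta)\rceil$, with $K$ a large constant.

Take distinct *roots* $x_1,\dots,x_j$ and integers $r_i\in(\ell_0,\ell_*]$. A *probe* is a function $g\in[0,1]$ of the clusters $\mathcal C_{x_i}$ that vanishes unless they are distinct and have diameters $r_i$. Write $|g|=\sum r_i$.

A probe depends on $\bigcup B(x_i,r_i)$, which has at most $9\ell_*|g|$ sites. Revealing the clusters in turn and using Lemma 1 gives
$$\pi(g)\le e^{-c_1|g|}.\tag{5}$$

**Lemma 4.** *Let $\ell\ge\ell_0$ and $0<\Delta<\theta\le1$. Let $h\in[0,1]$ depend on $U$, and put $W=U^{+300\ell}$. Let $\lambda$ be a measure on $G$ of mass at most one, with $\lambda(g)\le\pi(g)^\theta$ for all probes rooted in $W$. Then*
$$\lambda(Qh)\le e^{\varepsilon|W|}\pi(h)^{\theta-\Delta},\qquad\varepsilon=\delta^{-1}e^{-c_1\Delta\ell}.$$

*Proof.* Put $\zeta=e^{-c_1\ell}|W|$. Let $J=\{(x_i,r_i)\}$ range over the lists of roots in $W$ and diameters in $(\ell,\ell_*]$.

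Define $g_J$ as the value of $Qh$ when everything but the $\mathcal C_{x_i}$ is erased, times the indicator that these clusters are distinct and have diameters $r_i$. It is a probe, or a constant if $J$ is empty. In both cases $\lambda(g_J)\le\pi(g_J)^\theta$. By Lemma 3, $Qh\le e^\zeta\sum_Jg_J$.

Given the $\mathcal C_{x_i}$, the $\pi$-probability that no other large cluster meets $W$ is at least $e^{-\zeta}$, by Lemma 1(a) applied site by site. On that event $g_J\le e^\zeta Qh$. Hence $\pi(g_J)\le e^{2\zeta}\pi(h)$.

Combining this with (5),
$$\lambda(Qh)\le e^{3\zeta}\pi(h)^{\theta-\Delta}\sum_Je^{-c_1\Delta\sum r_i}\le e^{3\zeta}\big(1+\ell_*e^{-c_1\Delta\ell}\big)^{|W|}\pi(h)^{\theta-\Delta}.\qquad∎$$

### 3.4 Early times

A reflected update looks no farther than $\ell_*+2$. Call a *chain* a time-ordered sequence of rings whose successive sites are within that distance. Let $S_t$ be the event that no interval $[j,j+1]\cap[0,t]$, $j\in\mathbb Z$, contains a chain of $n=\lceil\delta^{-2}\rceil$ rings. Counting chains gives
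$$\mathbb P(S_{t_*}^c)\le 2t_*|\Lambda|\frac{(2\ell_*+5)^{2n}}{n!}\le e^{-1/\delta}.$$
On $S_t$, discrepancies travel at most $\delta^{-3}\lceil t\rceil/2$ in either process.

Let $\rho_t$ be the law of $\xi_t$, started from $\mu^0_\Lambda$, restricted to the event that $S_t$ holds and that the process stays in $G$ throughout $[0,t]$.

Call a measure $\rho$ on $G$ *$(\theta,\tau)$-tame* if, for all $s\le\tau$ and all probes $g$,
$$\mathbb E_\rho\big[\min\{g(\xi_s),g(\hat\xi_s)\};\,S_s\big]\le\pi(g)^\theta.$$
The minimum allows tameness to be checked with either process. The two processes agree until $G$ is left. So, for integers $t$ and $j\le\tau$, if $\rho_t$ is $(\theta,\tau)$-tame then $\rho_{t+j}$ is $(\theta,\tau-j)$-tame.

**Lemma 5.** *The measure $\rho_0$ is $(\frac14,\delta^{-1/10})$-tame. For $s\le\delta^{-1/10}$, the marginals of $\nu_s$ and $\pi$ on $B(0,\delta^{-1/10})$ are within $\delta^{1/2}$ in total variation.*

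*Proof.* We compare with the dynamics at $\beta_0$, for which $\mu_\Lambda^0$ is stationary.

The configuration on $U$ at time $s$ is affected only by rings reached from $U$ through backward chains with nearest-neighbour steps. Let $\mathcal N$ be their number. The update probabilities at $\beta$ and $\beta_0$ have ratio $1+O(\delta)$. Given the clocks, the likelihood ratio of these $\mathcal N$ updates therefore has second moment at most $e^{C\delta^2\mathcal N}$. We show that
$$\mathbb E\,e^{C\delta^2\mathcal N}\le e^{\delta^{3/2}|U|}.\tag{6}$$

Tile the plane by squares of side $m=\lceil\delta^{-1/9}\rceil$. Call a square *fast* if a backward nearest-neighbour chain of $m$ rings starts in it. This has probability at most $m^2(Cs/m)^m\le e^{-m}$, and depends only on that square and its eight neighbours.

Start from the squares within distance $2m$ of $U$, and add the fast squares joined to them through fast squares. All $\mathcal N$ rings lie in these squares or in adjacent ones.

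A prescribed set of $j$ added squares is fast with probability at most $e^{-mj/9}$. By Cauchy–Schwarz and the Poisson exponential moment, it contributes at most
$$\exp\big(C\delta^2m^3(|U|+j)-mj/18\big).$$
There are at most $C^j$ connected sets of $j$ squares containing a given one. The sum of the contributions is thus at most $\exp(C(\delta^2m^3+e^{-cm})|U|)$, which proves (6).

By Cauchy–Schwarz, $\nu_s$ and $\mu^0_\Lambda$ are within $(e^{\delta^{3/2}|U|}-1)^{1/2}$ on $U$. With Lemma 1(c) this gives the second assertion.

For a probe $g$, Cauchy–Schwarz, Lemma 1(b) and (5) give, for small $b$,
$$\nu_s(g)\le e^{9\delta^{3/2}\ell_*|g|}\mu^0_\Lambda(g)^{1/2}\le e^{Cb|g|}\pi(g)^{1/2}\le\pi(g)^{1/4}.\qquad∎$$

### 3.5 Exponentially long times

Choose $A\ge1$ so that $\tau_\ell=\lceil e^{A\gamma(\ell)}\rceil\ge27\ell\kappa_\ell$. Note that $2\ell\tau_{2\ell}\le\tau_\ell^5$. For a large constant $A'$, put
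$$\Delta_\ell=A'\,\frac{\gamma(\ell)+\log(1/\delta)}{\ell}.$$

The main step is that, while large clusters stay rare, the excess free energy becomes extremely small.

**Lemma 6.** *Let $\ell_0\le\ell\le\ell_*/100$, $\theta\le\frac14$ and $\theta'=\theta-2\Delta_\ell\ge\frac18$. Suppose that $t$ is an integer and $\rho_t$ is $(\theta,\ell\tau_\ell)$-tame. Then for every $U$ and every $h\in[0,1]$ depending on $U$,*
$$\rho_{t+\ell\tau_\ell}(h)\le\exp\big(1+\delta^9\tau_\ell^{-10}|U|\big)\,\pi(h)^{\theta'}.\tag{7}$$

*Proof.* Drop the subscripts $\ell$, and put $R=\delta^{-3}\tau$ and $U_j=U^{+jR}$.

Let $\Psi(\rho,U)$ be the least $\Psi\ge0$ such that $\rho(h)\le e^\Psi\pi(h)^{\theta'}$ for all $h\in[0,1]$ depending on $U$. By the remark after Lemma 1, $\Psi(\rho,U)\le C|U|$.

For $\rho=\rho_{t+j\tau}$ and $\rho'=\rho_{t+(j+1)\tau}$, with $0\le j<\ell$, we shall prove
$$\Psi(\rho',U)\le\log2+\Delta\,\Psi(\rho,U_5)+\varepsilon|U_5|,\tag{8}$$
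where $\varepsilon$ is as in Lemma 4. Since $\Delta\le1/16$, iterating $\ell$ times gives
$$\Psi(\rho_{t+\ell\tau},U)\le1+(2\varepsilon+C16^{-\ell})(11\ell R)^2|U|.$$
This implies (7) when $A'$ is large.

To prove (8), fix $h$ with $\alpha=\rho'(h)>0$ and write $\Psi=\Psi(\rho,U_5)$.

*Localization.* Let $f$ be the density of the marginal of $\rho$ on $U_5$ with respect to that of $\pi$. Let $M=(2e^\Psi/\alpha)^8$. Since $\pi(f>M)\le1/M$, we have $\rho(f>M)\le\alpha/2$.

Let $E_s$ be the event that $S_s$ holds and that no move in $U_4$ is rejected up to time $s$. Define
$$X=f(\hat\xi_0)\,\mathbf 1\{f(\hat\xi_0)\le M\}\,\mathbf 1_{E_\tau}\,h(\hat\xi_\tau).$$
The product $\mathbf 1_{E_\tau}h(\hat\xi_\tau)$ involves the initial configuration only on $U_5$. Hence $\alpha'=\mathbb E_\pi X\ge\alpha/2$.

The path measure $\mathbb M=(X/\alpha')\mathbb P_\pi$ therefore satisfies
$$H(\mathbb M|\mathbb P_\pi)\le\log\frac{2M}\alpha\le9\Big(\Psi+\log\frac2\alpha\Big).$$

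*A time of small dissipation.* Let $m_s$ be the law of $\hat\xi_s$ under $\mathbb M$. We use the Donsker–Varadhan type bound [19]
$$\int_0^\tau I(m_s)\,ds\le H(\mathbb M|\mathbb P_\pi).$$

To verify it, let $\hat L$ be the reflected generator, and for $z>0$ put $\varphi_s=\sqrt{m_s/\pi}+z$ and $V_s=-\hat L\varphi_s/\varphi_s$. The self-adjoint operator $\hat L+V_s$ has a positive null vector, so it is nonpositive. The Feynman–Kac formula gives $\mathbb E_\pi\exp\int_0^\tau V_s(\hat\xi_s)ds\le1$. The entropy inequality then gives $\int_0^\tau m_s(V_s)ds\le H(\mathbb M|\mathbb P_\pi)$, and we let $z\to0$.

Since $27\kappa/\tau\le1/\ell\le\Delta$, by (2) there is $s\le\tau$ such that $m=m_s$ satisfies
$$\sum_{i=1}^3H(m|mQ_i)\le\Delta\Big(\Psi+\log\frac2\alpha\Big).\tag{9}$$

*Inserting $Q$ at that time.* Split the path at $s$, and set
$$\lambda(\xi)=\mathbb E_\pi\big[f(\hat\xi_0);\,E_s,\ \hat\xi_s=\xi\big],\qquad u(\xi)=\mathbb E\big[h(\hat\xi_\tau);\,S_{[s,\tau]}\mid\hat\xi_s=\xi\big].$$
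Here $S_{[s,\tau]}$ is the condition on chains restricted to $[s,\tau]$. By the Markov property, $\alpha'm\le\lambda u$ pointwise. The function $u$ depends on $U_1$, and $\pi(u)\le\pi(h)$.

For any finite measure $\lambda$, the chain rule and data processing give
$$H(m|\lambda Q_i)=H(m|mQ_i)+H(mQ_i|\lambda Q_i)\le H(m|mQ_i)+H(m|\lambda).$$
This is a classical case of the entropy difference lemma of [20]. We apply it three times, after Jensen's inequality:
$$\log\lambda(Qu)\ge m(\log u)-H(m|\lambda Q)\ge\log\alpha'-\sum_iH(m|mQ_i).\tag{10}$$

Now let $g$ be a probe rooted in $U_2$, so that it depends on $U_3$. By locality, $\lambda(g)=\mathbb E_\rho[g(\hat\xi_s);E_s]$. On $E_s$ the reflected and unreflected processes agree on $U_3$, because their discrepancies originate outside $U_4$. Tameness therefore gives $\lambda(g)\le\pi(g)^\theta$.

So Lemma 4 applies to $\lambda$ and $u$. Together with (9) and (10) it yields
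$$(1+\Delta)\log\frac\alpha2\le\Delta\Psi+\varepsilon|U_2|+(\theta-\Delta)\log\pi(h).$$
Since $(\theta-\Delta)/(1+\Delta)\ge\theta'$, this proves (8). ∎

We now iterate over the scales $\ell_k=2^k\ell_0\le\ell_*/100$, writing $\tau_k$ and $\Delta_k$ for the corresponding parameters. Put $t_0=0$, $\theta_0=\frac14$ and
$$t_{k+1}=t_k+\ell_k\tau_k,\qquad\theta_{k+1}=\theta_k-2\Delta_k-\frac{2}{c_1\ell_0}.$$
There are $O(\log(1/\delta))$ scales, so the total decrease of $\theta_k$ is at most
$$C\big(\ell_0^{-1/3}+b+1/K\big).$$
Fix $K$ large and $b$ small so that this is less than $1/8$.

We claim that $\rho_{t_k}$ is $(\theta_k,\ell_k\tau_k)$-tame. For $k=0$ this follows from Lemma 5, because $t_1=\delta^{-o(1)}$.

Assume the claim for $k$. For $s\le\tau_k^5$ and $h\in[0,1]$ depending on $U$, apply (7) to the function $\xi\mapsto\mathbb E_\xi[h(\hat\xi_s);S_s]$. This gives
$$\mathbb E_{\rho_{t_{k+1}}}\big[h(\hat\xi_s);S_s\big]\le\exp\Big(1+\delta^9\tau_k^{-10}\big|U^{+\delta^{-3}\tau_k^5}\big|\Big)\pi(h)^{\theta_k-2\Delta_k}.\tag{11}$$
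For a probe $g$, the argument of the exponential is at most $1+\delta|g|\le2|g|/\ell_0$. By (5), $\rho_{t_{k+1}}$ is then $(\theta_{k+1},\tau_k^5)$-tame. As $\tau_k^5\ge\ell_{k+1}\tau_{k+1}$, the claim follows.

At the last scale $\tau_k\ge e^{cb^2/\delta}$, which exceeds $t_*$ if $a_0$ is small. Thus $\rho_s(g)\le\pi(g)^{1/8}$ for all probes and all $s\le t_*$.

A ring can take the process out of $G$ only if it is in or next to a cluster of diameter at least $\ell_*/3$. Adding the probabilities of starting outside $G$, of $S_{t_*}^c$, and of such a ring, we find
$$1-\rho_{t_*}(G)\le|\Lambda|e^{-c_0\ell_*}+e^{-1/\delta}+C|\Lambda|t_*e^{-c_1\ell_*/24}\le e^{-c/\delta}\tag{12}$$
for small $a_0$. By Lemma 1(a), the same bound holds for the probability of leaving $G$ before $t_*$ when starting from $\pi$. The constants $b$ and $a_0$ are now fixed.

### 3.6 Energy and self-correlation

Fix $N$. In this subsection the constants may depend on $N$, all times are at most $3e^{a/\delta}$, and $a\le a_0$ is small depending on $N$.

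*Comparison with $\pi$.* If $h\in[0,1]$ depends on $B(0,C(1+t))$, then
$$\nu_t(h)\le e^2\pi(h)^{1/8}+C(1+t)^{-N}.\tag{13}$$
For $t\le t_1=\delta^{-o(1)}$ this follows from Lemma 5. Any later $t$ lies in some interval $[t_{k+1},t_{k+1}+\tau_k^5]$, so that $t\le2\tau_k^5$. It then follows from (11) and (12).

*Relaxation in $\pi$.* If $s\ge1$ and $f\in[0,1]$ depends on $B(0,s)$, then
$$\pi\big(|P_sf-\pi(f)|\big)\le Cs^{-8N}.\tag{14}$$
To see this, take $\ell=\lceil C'\log s\rceil$ with $C'$ large. For large $s$ and small $a$ we have $\ell\le\ell_*/100$ and $\kappa_\ell\le\sqrt s$.

Let $F_r$, $r\le s$, be the evolution of $f$ under the reflected semigroup. By the exit bound and finite speed of propagation, $F_r$ is within $e^{-c/\delta}+Ce^{-cs}$ in $L^2(\pi)$ of $P_rf$, and also of a function $F'\in[0,1]$ that depends on $B(0,Cs)$.

By Lemma 3, $QF'$ is within $Cs^2e^{-c_1\ell}$ of a constant unless a large cluster meets $B(0,Cs+300\ell)$. That event has probability at most $Cs^2e^{-c_0\ell}$. Since $\|F-QF\|_2\le\sum_i\|F-Q_iF\|_2$, (2) gives
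$$\operatorname{Var}_\pi F_r\le C\sqrt s\;\mathcal E(F_r)+Cs^{-16N}.$$
Integrating $\frac{d}{dr}\operatorname{Var}_\pi F_r=-2\mathcal E(F_r)$ over $[0,s]$ proves (14).

Finite speed of propagation now lets us combine (13) and (14):
$$\nu_t\big(|P_sf-\pi(f)|\big)\le Cs^{-N}\qquad(1\le s\le t).\tag{15}$$

*Proof of (i).* We may assume $N\ge5$. Let $f$ be the indicator that a given bond at the origin joins different colours, and let $e_\delta=2\pi(f)$. Lemma 1(c) with $\beta_0=\beta_q$ gives $|e_\delta-e_{\rm dis}|\le C\delta$.

Taking both times in (15) equal to $t/2$ gives $|e(t)-e_\delta|\le C(1+t)^{-N}$. For $t\ge\delta^{-1/10}$ this is at most $C\delta^{1/2}$, and Lemma 5 covers the earlier times. ∎

*Proof of (ii).* Let $f_j=\mathbf 1\{\sigma_0=j\}$, so that $\pi(f_j)=1/q$ by symmetry. Then $c(t,t_w)=\nu_{t_w}(\Phi_t)$, where
$$\Phi_t=\frac q{q-1}\sum_{j=1}^qf_j\Big(P_tf_j-\frac1q\Big).$$
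Define $c_\delta(t)=\pi(\Phi_t)$. By Jensen's inequality and (15),
$$\nu_{t_w}\big(|P_tf_j-1/q|\big)\le\nu_{t_w+t/2}\big(|P_{t/2}f_j-1/q|\big)\le C(1+t)^{-N}.$$
This is the first bound. By (14) it also holds for $c_\delta$, so the second bound follows when $t\ge ct_w$.

When $t<ct_w$ with $c$ small, $\Phi_t$ is within $Ce^{-ct_w}$ of a bounded function depending on $B(0,t_w/2)$. Apply (15) to that function, with both times equal to $t_w/2$. ∎

### 3.7 The end of the plateau

*Proof of (iii).* Here $\Lambda$ is an arbitrarily large box, and $\mu$ and $\nu_t$ denote spin laws on it. Cut $\Lambda$ into squares of side $n$ by a grid of sites.

The relative entropy of the grid spins is at most $C|\Lambda|/n$. Given these spins, $\mu$ is a product over the squares, and each factor has logarithmic Sobolev constant at most $e^{Cn}$ [16,17]. The entropy production dominates the Dirichlet form of $\sqrt{\nu_t/\mu}$. The chain rule therefore gives
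$$H(\nu_t|\mu)\le\frac{C|\Lambda|}{n}-e^{Cn}\frac d{dt}H(\nu_t|\mu).$$
Since $H(\nu_0|\mu)\le C|\Lambda|$, the choice $n=\lceil c\log t\rceil$ yields $H(\nu_t|\mu)\le C|\Lambda|/\log t$.

By the entropy inequality,
$$\delta\,\nu_t(\mathcal H)\le H(\nu_t|\mu)+\log\mu\big(e^{\delta\mathcal H}\big).$$
Divide by $|\Lambda|$ and let $\Lambda\uparrow\mathbb Z^2$. The last term tends to the integral of the equilibrium energy per site over $(\beta_q,\beta_q+\delta)$, which is at most $\delta e_{\rm ord}$. ∎

## 4. Conclusions

The two signatures of metastability seen in [5], an energy plateau and a fast relaxation without ageing, are present on the infinite square lattice for every $q\ge5$. The logarithm of the lifetime is of order $1/(\beta-\beta_q)$, as classical nucleation theory predicts. The shrinking interval of [4] is defined through the equilibrium energy distribution, and it does not imply that the dynamical metastable state disappears.

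Two questions remain open. The constants in the upper and lower bounds on the lifetime do not match, and a Wulff construction as in [2] should give the exact one. Also, the initial state here is a disordered equilibrium state within $\delta$ of the transition, so a direct quench from infinite temperature is not covered.
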